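# Minimal triangulations of negatively curved manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** By the theorems of Heawood, Ringel and Jungerman, the least number of vertices needed to triangulate a closed hyperbolic surface is of the order of the square root of its area. We prove the same law in every dimension $d\ge 4$. Let $M$ be a closed $d$-manifold of volume $V$, with sectional curvatures in $[-\kappa^2,-1]$. Our main results are the following. $(a)$ Every $n$-vertex triangulation of $M$ has at least $(d+1)n-\binom{d+2}{2}+cV$ edges, where $c=c(d,\kappa)>0$. In particular $n\ge\sqrt{2cV}$. $(b)$ If the injectivity radius of $M$ is at least $\varepsilon$, then $M$ has a combinatorial triangulation with at most $C\sqrt V$ vertices and at most $CV$ faces, where $C=C(d,\kappa,\varepsilon)$. Thus, for these manifolds, the minimum of every face number is determined up to a constant factor, and one triangulation realizes all these orders of magnitude. Result $(a)$ adds a volume term to the Lower Bound Theorem. The classical estimates give only $n\ge cV^{1/(\lfloor d/2\rfloor+1)}$. Result $(b)$ follows from a statement with no curvature hypothesis: $(c)$ a connected combinatorial $d$-manifold with $N$ vertices of bounded degree can be retriangulated with $O(\sqrt N)$ vertices and $O(N)$ facets. The proofs use generic rigidity, a volume estimate for hulls, and a scheduling argument from packet routing.

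## 1 Preliminaries

Simplicial complexes are finite, apart from covering spaces. We write $f_j(X)$ for the number of $j$-faces of $X$. In a pure $d$-dimensional complex, the $d$-faces are the *facets* and the $(d-1)$-faces are the *ridges*. The *degree* of a vertex is its number of neighbours. Combinatorial manifolds are closed, and [22] is our reference for pl topology.

To *star* a new vertex $v$ in a face $\alpha$ is to replace $\alpha*\mathrm{lk}(\alpha)$ by $v*\partial\alpha*\mathrm{lk}(\alpha)$. A *stacked sphere* arises from the boundary of a simplex by repeated starring in facets. A stacked $(d-1)$-sphere $\Lambda$ bounds a $d$-ball which has fewer facets than $\Lambda$, and whose faces of dimension at most $d-2$ all lie in $\Lambda$.

**Definition 1.1.** A *$d$-circuit* is a minimal non-empty set of $d$-simplices whose boundary modulo 2 is zero. We identify it with the complex it generates. For a $d$-circuit $Z$, put
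$$g_2(Z)=f_1(Z)-(d+1)f_0(Z)+\binom{d+2}{2}.$$

Every cycle modulo 2 is a sum of disjoint circuits, and every triangulation of a closed connected manifold is a circuit. If $Z$ has $n$ vertices, then $g_2(Z)\le f_1(Z)$ and $g_2(Z)\le\binom{n-d-1}{2}$.

**Definition 1.2.** Place the vertices of a graph $G$ at generic points $p_v\in\mathbb R^r$. An *$r$-stress* is a real function $\omega$ on the edges such that $\sum_w\omega_{vw}(p_v-p_w)=0$ for each $v$. The dimension of the space of $r$-stresses is denoted by $s_r(G)$. For a complex, $s_r$ refers to its edge graph.

Passing to a subgraph cannot increase $s_r$. Whiteley's cone lemma [25] says that $s_{r+1}(u*G)=0$ if and only if $s_r(G)=0$.

Kalai [13] recognised the Lower Bound Theorem as a statement about stresses. In the following version, the first assertion is due to Fogelsanger [9] and the second to Cruickshank, Jackson and Tanigawa [8].

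**Theorem 1.** (Lower Bound Theorem for circuits) *If $Z$ is a $d$-circuit and $d\ge2$, then $s_{d+1}(Z)=g_2(Z)$. If $d\ge3$ and $g_2(Z)=0$, then $Z$ is a stacked sphere.*

Bagchi and Datta [1] study handle addition along two facets. We need the same operation along larger balls.

**Lemma 1.1.** *Let $B,B'$ be disjoint induced subcomplexes of a combinatorial $d$-manifold $Y$, both combinatorial $d$-balls. Let $\psi:\partial B\to\partial B'$ be an isomorphism. Suppose that no edge joins $B$ to $B'$, and that $x$ and $\psi(x)$ have no common neighbour for any vertex $x$ of $\partial B$. Delete the interior faces of both balls and identify each $x$ with $\psi(x)$. The result is a combinatorial manifold, obtained from $|Y|$ by adding a 1-handle.*

**Proof.** No face contains both $x$ and $\psi(x)$. So it suffices to show that only corresponding faces of $\partial B$ and $\partial B'$ are identified. Let $\alpha\ne\alpha'$ have the same image. Some vertex of $\alpha\setminus\alpha'$ is identified with a vertex of $\alpha'\setminus\alpha$. These two vertices have no common neighbour, so $\alpha\cap\alpha'=\emptyset$. Hence all vertices of $\alpha$ and $\alpha'$ lie in $B\cup B'$. As no edge joins the two balls, and both are induced, one of $\alpha,\alpha'$ is a face of $\partial B$ and the other is its image under $\psi$. $\Box$

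## 2 Edges and volume

Novik and Swartz [20] proved that $g_2\ge\binom{d+2}{2}\beta_1$ for orientable manifolds of dimension $d\ge3$. Murai and Novik [17] replaced $\beta_1$ by the rank of the fundamental group. Swartz [23] showed that a bound on $g_2$ leaves only finitely many pl manifolds in each dimension. Here we bound $g_2$ from below by the volume.

In this section $d\ge4$, and $M$ is a closed connected Riemannian $d$-manifold with sectional curvatures in $[-\kappa^2,-1]$. Implied constants depend only on $d$ and $\kappa$. In the universal cover $\widetilde M$, put
$$(p|q)_x=\tfrac12\big(\mathrm{dist}(x,p)+\mathrm{dist}(x,q)-\mathrm{dist}(p,q)\big).$$
The space $\widetilde M$ is CAT$(-1)$ (see [7]). So there is an absolute integer $\delta\ge1$ with
$$(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta. \tag{1}$$
If $\theta=\angle_x(p,q)$, then comparison with the hyperbolic plane gives
$$\sin(\theta/2)\le e^{-(p|q)_x},\qquad \cosh \mathrm{dist}(x,[p,q])\le 1/\sin(\theta/2). \tag{2}$$

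For a finite non-empty set $P\subset\widetilde M$, let $H(P)$ consist of the points $x\notin P$ for which the directions from $x$ to the points of $P$ do not lie in an open hemisphere. In constant curvature, the next lemma follows from a theorem of Benjamini and Eldan [3] on convex hulls. For earlier estimates in variable curvature, see Bowditch [5].

**Lemma 2.1.** $\mathrm{vol}\,H(P)=O(\#P)$.

**Proof.** Fix $o\in P$ and write $|x|=\mathrm{dist}(o,x)$. For $x\in H(P)$, choose $p_x\in P$ with $\angle_x(o,p_x)\ge\pi/2$. By (2), $(o|p_x)_x\le1$. Put
$$\lambda(x)=\min_{q\in P}\max\{(q|o)_x,(q|p_x)_x\},$$
and let $q_x$ attain the minimum. For integers $k\ge0$, let $H_k=\{x\in H(P):k\le\lambda(x)<k+1\}$. Put $R=4+4\delta$. The two claims below show that $H_k$ has outer measure $O((k+1)e^{-k}\#P)$, and the lemma follows by summing over $k$.

*Claim 1.* For $x\in H_k$, the part of $H_k$ within distance $R$ of $x$ has outer measure $O(e^{-k})$.

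We may assume that $k>R+3$. Let $y$ lie in this part, and put $\eta=\pi e^{-k}$. By (2), each direction from $y$ to a point of $P$ is within $\eta$ of the direction to $o$ or of the direction to $p_y$. These directions lie in no open hemisphere, so $\angle_y(o,p_y)\ge\pi-2\eta$.

Now $(p_x|o)_y\le1+R<k$. Hence $(p_x|p_y)_y\ge k$, and so $\angle_y(o,p_x)\ge\pi-3\eta$. By (2), $y$ is within $O(e^{-k})$ of the geodesic $[o,p_x]$. Only a piece of bounded length of this geodesic is involved. All such $y$ are therefore covered by $O(e^k)$ balls of radius $O(e^{-k})$. This proves Claim 1.

*Claim 2.* A set $E\subseteq H_k$ whose points are at mutual distance at least $R$ has $O((k+1)\#P)$ elements.

For $p,q\in P$, put $\langle p,q\rangle=(p|q)_o$ if $p\ne q$, and $\langle p,p\rangle=\infty$. This function also satisfies (1). Let $E_r=\{x\in E:r\le|x|<r+1\}$ for integers $r\ge0$. For $x\in E_r$ we have $(x|p_x)_o\ge r-1$. If $x,x'\in E_r$ and $\langle p_x,p_{x'}\rangle\ge r$, then (1) gives $\mathrm{dist}(x,x')<R$. Hence
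$$\langle p_x,p_{x'}\rangle<r\quad\text{for distinct }x,x'\in E_r. \tag{3}$$
Put $a=k+3$. The identity $(p|q)_o=|x|+(p|q)_x-(p|o)_x-(q|o)_x$ gives
$$r-a\le(p_x|q_x)_o\le r+a\quad\text{for }x\in E_r. \tag{4}$$

If $q_x=p_x$, then $|p_x|$ is within $a$ of $r$. By (3), there are at most $(2a+1)\#P$ such points in $E$. Discard them.

Let $\nu(t)$ be the largest size of a subset of $P$ in which $\langle p,q\rangle<t$ for all distinct $p,q$. Put $s=r-a-3\delta$ and $t=r+a+2\delta$. We show that
$$\#E_r\le2(\nu(t)-\nu(s)). \tag{5}$$
Take a set $Q$ realizing $\nu(s)$, and call $p,q$ *close* if $\langle p,q\rangle\ge t$. Suppose that, for at least half of the $x\in E_r$, the point $p_x$ is close to no point of $Q$. By (3), we can add all these points to $Q$, and (5) follows.

Otherwise, for at least half of the $x\in E_r$, the point $p_x$ is close to some $y_x\in Q$. By (1) and (3), these $y_x$ are distinct. By (1) and (4), $q_x$ is not close to $y_x$, and $\langle q_x,y_x\rangle\ge r-a-\delta$. If $q_x$ were close to another point of $Q$, or to another $q_{x'}$, then (1) would give two distinct points $y,y'\in Q$ with $\langle y,y'\rangle\ge s$. So we can add all these $q_x$ to $Q$, and (5) follows again.

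The function $\nu$ is non-decreasing and at most $\#P$. Summing (5) over $r$ gives $\#E\le2(2a+5\delta)\#P$. $\Box$

Call a complex $X$ *essential* if some map $|X|\to M$ is non-zero on $H_d(\,\cdot\,;\mathbb Z_2)$.

**Lemma 2.2.** *If $X$ is essential, then $\mathrm{vol}(M)=O(f_1(X))$.*

**Proof.** We may assume that $X$ is connected. Let $\phi:|X|\to M$ be such a map, and lift it to an equivariant map $\tilde\phi:|\widetilde X|\to\widetilde M$, where $\widetilde X$ is the pullback of the universal cover. Send the point $\sum t_iv_i$ of a simplex of $\widetilde X$ to the unique minimum of the strictly convex function
$$x\mapsto\sum t_i\,\mathrm{dist}(x,\tilde\phi(v_i))^2.$$
This defines a continuous equivariant map, equivariantly homotopic to $\tilde\phi$ along geodesics. The induced map $|X|\to M$ is non-zero on $H_d$, so it is onto.

For a vertex $v$ of $\widetilde X$, let $P_v$ be the image under $\tilde\phi$ of $v$ and its neighbours. The gradient of the above function vanishes at its minimum. Hence every simplex containing $v$ is mapped into $H(P_v)\cup P_v$. Take one $v$ over each vertex of $X$. The projections of these sets cover $M$, and $\sum\#P_v\le f_0(X)+2f_1(X)$. Now apply Lemma 2.1. $\Box$

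It remains to replace $f_1$ by $g_2$. The use of stresses supported near a vertex goes back to Kalai [13]; see also Nevo and Novinsky [18].

**Lemma 2.3.** *If $X$ is an essential $d$-circuit, then there is an essential $d$-circuit $Z$ with $f_1(Z)\le(d+2)(2d+5)\,g_2(X)$.*

**Proof.** Among the essential $d$-circuits with $g_2\le g_2(X)$, choose $Z$ with the fewest facets. Let $u$ be a vertex of $Z$. Its link is a $(d-1)$-cycle, and so contains a circuit $\Lambda$. We claim that $s_d(\Lambda)>0$.

Otherwise, by Theorem 1, $\Lambda$ is a stacked sphere. Let $B$ be the ball described in Section 1. Since $d\ge4$, the 2-skeleton of $u*B$ lies in $Z$. Since $M$ is aspherical, the map to $M$ extends over $Z\cup(u*B)$. Hence the cycle
$$Z'=Z+\partial(u*B)=Z+u*\Lambda+B$$
has non-zero image in $H_d(M;\mathbb Z_2)$, and so does some circuit $Z''\subseteq Z'$. This circuit has fewer facets than $Z$, and its edge graph is a subgraph of that of $Z$. By Theorem 1, $g_2(Z'')\le g_2(Z)$. This contradiction proves the claim.

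Let $G$ be a minimal subgraph of $\Lambda$ with $s_d(G)>0$, and let $v$ be a vertex of $G$. As $G\subseteq v*(G-v)$, the cone lemma gives $s_{d+1}(G)=0$. It also gives $s_{d+1}(u*G)>0$. So $Z$ has a $(d+1)$-stress $\omega_u$ which is supported in the star of $u$ and is non-zero on some edge at $u$.

When $u$ runs over pairwise non-adjacent vertices, the stresses $\omega_u$ are linearly independent. Put $n=f_0(Z)$ and $e=f_1(Z)$. Turán's theorem now gives $g_2(Z)\ge n^2/(2e+n)$. If $e\le(d+2)n$, this is at least $e/((d+2)(2d+5))$. If $e>(d+2)n$, then $g_2(Z)\ge e-(d+1)n\ge e/(d+2)$. $\Box$

Lemmas 2.2 and 2.3 together prove:

**Theorem 2.** (Lower Bound Theorem with a volume term) *For $d\ge4$ there is $c=c(d,\kappa)>0$ such that every essential $d$-circuit $X$ satisfies*
$$f_1(X)\ \ge\ (d+1)f_0(X)-\binom{d+2}{2}+c\,\mathrm{vol}(M).$$
*In particular, this holds for every triangulation of $M$, and for every triangulation of a closed connected manifold that maps to $M$ with odd degree.*

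## 3 Timetables

In Section 4 we shall identify vertices without creating multiple edges. The next lemma decides which vertices to identify. It is a variant of the packet routing theorem of Leighton, Maggs and Rao [16], and we follow the method of conditional expectations used by Rothvoss [21].

Let $G$ be a graph whose vertices are arranged in disjoint sequences, called *rows*. Each row has a *type* in $\{1,\dots,T\}$, which its vertices inherit. Given a function $\beta$ on the vertices, a *slot* is the set of all vertices with a given type and a given value of $\beta$.

**Lemma 3.1.** *For all $T$ and $D$ there is a number $\mu$ with the following property. Suppose that $G$ has degrees at most $D$ and that adjacent vertices have different types. Suppose also that each row has at most $L$ terms and that there are at most $L$ rows of each type. Then there is $\beta:V(G)\to\mathbb Z_{4L}$ such that*

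*$(a)$ $\beta$ increases by $1$, $2$ or $3$ from each term of a row to the next, and*

*$(b)$ any two slots are joined by at most $\mu$ edges.*

**Proof.** By $(a)$, a slot meets each row at most once, so at most $DL$ edges leave it. We may therefore assume that $L$ is large. Fix an integer $A$, large in terms of $D$. Put $a_j=A^{2^{J-j}}$ for $0\le j\le J$, where $J$ is chosen so that $L^{1/20}<a_0\le L^{1/10}$. Thus $a_j=a_{j+1}^2$.

Let $\chi$ be the continuous function which is $1$ on $[0,1]$, is $0$ outside $(-1,2)$, and is linear on the two remaining intervals. For each row take independent uniform random variables $\theta\in\mathbb Z_{4L}$ and $\xi_{j,i}\in\{0,\dots,a_j-1\}$. We call $j$ the *level* of $\xi_{j,i}$. Give the $p$-th term of the row the value
$$\beta=\theta+\Big\lfloor 2p+\sum_{j,i}\xi_{j,i}\,\chi(p/a_j^2-i)\Big\rfloor .$$
The sum lies between $0$ and $6a_0$. As a function of $p$, its slope has absolute value at most $\sum_j2/a_j\le1$. So $(a)$ always holds.

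Each vertex depends on at most three variables of each level, and one of these has coefficient $1$. Therefore, as long as the variables of level $j$ remain random, a vertex takes any given value with probability at most $1/a_j$.

A *window* is a set of at most $3a_0^2$ consecutive terms of a row. The vertices affected by one $\xi_{j,i}$ lie in a window. So do the vertices of a row that can take a given value once $\theta$ is fixed.

We fix the variables one type at a time. Besides $(b)$, we ensure that

$(*)$ *at most $9D$ edges join any window to any slot.*

Suppose that the types before $t$ have been treated. A *cell* is a pair consisting of a slot of an earlier type and a value $b\in\mathbb Z_{4L}$. Its *load* is the number of edges from that slot to vertices of type $t$ with value $b$. The expected load is at most $D$.

We fix the variables of type $t$ in steps. First come all the $\theta$'s. Then, for $j=0,\dots,J-1$, come the $\xi_{j,i}$, in three steps according to $i$ modulo 3. Put $a=a_0$ in the first step, and $a=a_{j+1}$ in the steps of level $j$. We shall arrange that each step raises the conditional expected load of every cell by at most $a^{-1/4}$. For large $A$ these increments sum to at most 1, so all expected loads stay below $D+1$.

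In a given step, each vertex depends on at most one of the variables being fixed. So the new expected load of a cell is a non-negative constant plus a sum of independent terms, one for each variable. By $(*)$ for the earlier types, each term lies in $[0,9D/a]$. By Chernoff's inequality, the increment exceeds $a^{-1/4}$ with probability at most $\exp(-c\sqrt a)$, where $c=c(D)>0$. Call this event *bad*.

Consider the first step. There are $O(L^2)$ cells, so with probability tending to 1 no bad event occurs. Suppose that $(*)$ fails for a slot of type $t$, for some later choice of the $\xi$'s. Then a window has ten neighbours, in distinct rows of type $t$, whose numbers $\theta+2p$ are within $6a_0$ of each other. The probability of this is
$$O\big(L^2\cdot a_0^{20}\cdot(a_0/L)^9\big)=o(1).$$
So the $\theta$'s can be chosen to avoid both kinds of failure.

Consider a step of level $j$. The unfixed variables affecting a vertex have at most $\prod_{i\ge j}a_i^3\le a_j^6$ joint values. So the vertex has at most $a_j^6$ possible values, each of probability at least $a_j^{-6}$. It follows that the load of a cell depends on at most $(D+1)a_j^6$ variables of this step, and that each variable affects at most $3Da_j^8$ cells. Thus a bad event shares variables with $O(a_j^{14})$ others, and it has probability at most $\exp(-ca_j^{1/4})$. For large $A$, the Lovász local lemma gives a choice with no bad event.

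Finally only level $J$ remains, and every possible value of a vertex has probability at least $A^{-3}$. So any choice of the remaining variables gives loads at most $\mu=(D+1)A^3$. $\Box$

## 4 A construction

In this section $d\ge4$, and $X$ is a connected combinatorial $d$-manifold with $N$ vertices, all of degree at most $\Delta$. The word *bounded* and the symbol $O$ refer to constants depending only on $d$ and $\Delta$.

Newman [19] reduced the number of vertices of a complex by identifying vertices of equal colour. Such identifications destroy a manifold. We shall arrange the vertices on long cycles, identify whole cycles by Lemma 1.1, and then cancel the resulting handles. The first two lemmas adapt Walkup's use of spanning trees of simplices [24].

**Lemma 4.1.** *$X$ is pl homeomorphic to a combinatorial manifold $Y_0$ with bounded degrees and $O(N)$ facets, which has a sequence of facets $F_1,\dots,F_m$ covering all its vertices, such that for $j\ge2$:*

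*$(a)$ $F_{j-1}\cap F_j$ is a ridge, and*

*$(b)$ the remaining vertex $u_j$ of $F_j$ lies in none of $F_1,\dots,F_{j-1}$.*

**Proof.** The boundary of a non-empty proper set of facets of $X$ is a non-zero $(d-1)$-cycle, so it has at least $d+1$ ridges. Hence the dual graph of $X$ is 4-edge-connected. By Jaeger [11], such a graph has a closed trail through all its nodes.

Star a vertex in each facet. This replaces each node of the dual graph by a complete graph, with one node for each incident edge. The trail then extends to a Hamiltonian cycle. So the new complex $X'$ has an ordering $E_1,E_2,\dots$ of all its facets in which consecutive facets share a ridge.

The standard cubical subdivision of $X'$ has one cube for each pair $\emptyset\ne\sigma\subseteq\tau$ of faces. Let $D(\sigma,\tau)$ be the dual cell of this cube. It is a pl ball, whose faces are the $D(\sigma',\tau')$ with $\sigma'\subseteq\sigma$ and $\tau'\supseteq\tau$. Its vertices are the pairs $(v,E)$, where $v\in\sigma$ and $E\supseteq\tau$ is a facet. Two such cells meet in a cell or not at all.

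The cells $D(E_i,E_i)$ are disjoint $d$-simplices which cover all the vertices. For the ridge $R=E_i\cap E_{i+1}$, the cell $D(R,R)$ is a prism joining two consecutive ones.

Order the vertices so that those of $D(E_i,E_i)$ precede those of $D(E_{i+1},E_{i+1})$. Triangulate the cells by increasing dimension, each as the cone from its first vertex over the faces not containing that vertex. Those faces form the antistar of the vertex in the boundary sphere, which is a pl ball. So we obtain a combinatorial manifold $Y_0$ pl homeomorphic to $X$, with bounded degrees and $O(N)$ facets.

A prism with bottom $x_1<\dots<x_d$ and top $y_1,\dots,y_d$ is divided into the simplices $\{x_1,\dots,x_k,y_k,\dots,y_d\}$, for $k=d,\dots,1$. Insert these simplices between the consecutive $D(E_i,E_i)$. This gives the required sequence. $\Box$

Choose indices $1=m_1<\dots<m_{S+1}=m+1$ whose consecutive differences lie between $\sqrt m$ and $3\sqrt m$. Then $S\le\sqrt m=O(\sqrt N)$. Put $U_s=\{u_j:m_s<j<m_{s+1}\}$.

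**Lemma 4.2.** *$Y_0$ is pl homeomorphic to a combinatorial manifold $Y_1$ with $O(N)$ facets and with additional vertex sets $W_1,\dots,W_S$, each of size $d+1$, such that:*

*$(a)$ the edges of $Y_1$ are those of $Y_0$, together with edges from $W_s$ to $W_s\cup F_{m_s}\cup U_s$;*

*$(b)$ $W_s$ contains a $(d-2)$-face $\rho_s$, whose link is a cycle $C_s$ on $U_s$, two vertices of $F_{m_s}$ and two vertices of $W_s$.*

**Proof.** Fix $s$. Given a $(d-2)$-face $\rho$, a *comb* on a ridge $R$ is a sequence of facets
$$G_i=\{r_0,\dots,r_{d-i},z_1,\dots,z_i\},\qquad1\le i\le d-1,$$
for some numberings $R=\{r_0,\dots,r_{d-1}\}$ and $\rho=\{z_1,\dots,z_{d-1}\}$.

Write $F_{m_s}=\{r_0,\dots,r_{d-1},w\}$, where $w\notin F_{m_s+1}$. Let $W_s$ contain a new vertex $x'$ for each $x\in F_{m_s}$. Replace $F_{m_s}$ by all the other facets of the boundary of the cross-polytope with opposite pairs $\{x,x'\}$. The face $\rho=\{w',r'_{d-1},\dots,r'_2\}$ has link $r_0r_1r_0'r_1'$, and there is a comb on $F_{m_s}\cap F_{m_s+1}$.

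Suppose that $m_s<j<m_{s+1}$ and that we have a comb on $R=F_{j-1}\cap F_j$. The vertex $u=u_j$ is not yet adjacent to $\rho$. Replace the ball $F_j\cup G_1\cup\dots\cup G_{d-1}$ by the cone from $u$ over those of its boundary ridges which miss $u$. This is a sequence of bistellar moves. It creates the edges $uz_i$, destroys no edge, and inserts $u$ between $r_0$ and $r_1$ in the link of $\rho$.

The new facets are the sets $G_i-x+u$, where $x\in G_i$, $x\ne z_i$, and $x\ne r_{d-i}$ if $i\le d-2$. If $j+1<m_{s+1}$, the next ridge is $F_j\cap F_{j+1}=R-r_h+u$ for some $h$. For $h\le1$, the facets $G_i-r_h+u$ form a comb on it. For $h\ge2$, put $k=d-h$. Then the facets
$$G_i-r_h+u\ \ (i<k),\qquad G_{i+1}-z_k+u\ \ (k\le i\le d-2),\qquad G_{d-1}-r_1+u$$
form a comb on it. So we can insert all of $U_s$, and we put $\rho_s=\rho$. The operations for different $s$ affect different facets. $\Box$

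**Theorem 3.** *For $d\ge4$, every connected combinatorial $d$-manifold with $N$ vertices, all of degree at most $\Delta$, is pl homeomorphic to a combinatorial manifold with $O(\sqrt N)$ vertices and $O(N)$ facets. The constants depend only on $d$ and $\Delta$.*

**Proof.** We modify $Y_1$. Each vertex will either be *private* or have a *type*. There will be only $O(\sqrt N)$ private vertices.

*Step 1: types and shields.* The vertices of the sets $F_{m_s}$ and $W_s$ are private. Each remaining vertex lies on exactly one cycle $C_s$. Give these vertices types in $\{4,\dots,T\}$, with $T$ bounded, so that adjacent vertices have different types.

For each edge $xy$ of each $C_s$, star three vertices successively in facets containing $\rho_s$, so that this edge of the link becomes a path $x\,w_1w_2w_3\,y$. Call $w_k$ a *$k$-shield*, and give it type $k$. There is one exception: on one edge of each $C_s$, all three shields are private. We keep the name $C_s$ for the longer cycle.

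Put $1^*=2$, $2^*=3$, $3^*=1$, and $t^*=1$ for $t\ge4$. Then $t^*\ne t$ and $t^{**}\ne t$ for all $t$.

*Step 2: one cycle for each type.* Starring a vertex in a $(d-2)$-face with link $C_s$ produces $d-1$ faces with that link. So, with boundedly many new private vertices for each $s$, we obtain distinct $(d-2)$-faces $\rho_{s,1},\dots,\rho_{s,T}$ with link $C_s$. Their stars share no facet.

Let $w$ be a vertex in the link of $\rho_{s,t}$. To *hide* $w$ is to star a new vertex $h$, of type $t$, in the ridge $\rho_{s,t}\cup\{w\}$. Then $h$ takes the place of $w$ in this link. Its neighbours are $w$, the vertices of $\rho_{s,t}$, and its two neighbours in the link.

Hide every vertex of $C_s$ which is not of type $t$, leaving the $t^*$-shields to the last. The link of $\rho_{s,t}$ becomes a cycle $C_{s,t}$. The cycles $C_{1,t},\dots,C_{S,t}$ partition the vertices of type $t$, and their edges are the only edges between such vertices.

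A vertex of $C_{s,t}$ that hides a $t^*$-shield $w$ is called *waiting*. Its two edges on $C_{s,t}$ have link $\partial(\rho_{s,t}\cup\{w\})$. By starring in such edges, we may later replace it by a path of waiting vertices of any positive length. Off the cycle, each vertex of this path is adjacent only to $w$ and to $\rho_{s,t}$.

Every fourth vertex of $C_{s,t}$ is waiting. The triples between them are called *blocks*. The blocks of $C_{s,t}$ form a row of type $t$, read cyclically from the waiting vertex which hides a private shield.

Let $G$ be the graph on the blocks, two blocks being adjacent if some edge joins them. Its degrees are bounded, and adjacent blocks have different types. Note that if a waiting vertex hides a non-private shield $w$, then the preceding block is adjacent in $G$ to the block containing $w$.

*Step 3: colours.* Apply Lemma 3.1 to $G$ with $L=\lceil3\sqrt m\,\rceil+4$. Call two distinct blocks in the same slot *rivals* if either

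(i) they have neighbours in $G$ of a common type whose values of $\beta$ differ by at most 3, or

(ii) both are adjacent to the same vertex of $Y_0$.

By Lemma 3.1$(b)$, each block has boundedly many rivals. So, for some bounded $q$, we can give each block an *offset* $o\in\{0,\dots,q-1\}$ such that rivals have different offsets.

Give the vertices of a block, in order, the *colours*
$$4(q\beta+o)+1,\quad4(q\beta+o)+2,\quad4(q\beta+o)+3$$
in $\mathbb Z_{16qL}$. By Lemma 3.1$(a)$, the blocks of a row occur in the correct cyclic order, and at least one colour is skipped between consecutive blocks. Replace the waiting vertices by paths carrying the skipped colours. Then $C_{s,t}$ has length $16qL$ and runs through all the colours in order. Each waiting path has fewer than $16q$ vertices, except possibly the one at the private shield.

The *label* of a non-private vertex is the pair consisting of its type and its colour.

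*Claim.* Distinct edges whose ends have two different types never carry the same pair of labels. No private vertex has two neighbours with the same label.

Let $xy$ and $x'y'$ carry the same labels, where $x,x'$ have type $t'$ and $y,y'$ have type $t\ne t'$. Since $t^{**}\ne t$, we may assume that $(t')^*\ne t$. Then $x$ and $x'$ are not waiting. So they lie in blocks with the same slot and the same offset.

The block of $x$ has a neighbour in $G$ of type $t$: the block containing $y$, or the block preceding $y$ if $y$ is waiting. If $y$ has colour $4qb+i$ with $0\le i<4q$, this neighbour has its value in $\{b-3,\dots,b\}$. The same holds for $x'$. By (i), the blocks of $x$ and $x'$ coincide, and so $x=x'$.

If $y$ and $y'$ both lie in blocks, then (i) gives $y=y'$ in the same way. Otherwise $x$ is a shield. All its neighbours of type $t$ then lie on one cycle $C_{s,t}$, and again $y=y'$.

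A private vertex of $Y_0$ has no waiting neighbour, so (ii) applies to it. Any other private vertex has all its neighbours of a given type on one cycle. This proves the claim.

*Step 4: identification.* Subdivide each simplex $\rho_{s,t}$ with boundedly many interior vertices, so that it contains three disjoint interior $(d-2)$-faces $\rho^-_{s,t}$, $\rho^0_{s,t}$, $\rho^+_{s,t}$. Extend this to its star by joining with $C_{s,t}$. The new vertices are private. The balls $B^\pm_{s,t}=\rho^\pm_{s,t}*C_{s,t}$ are induced subcomplexes.

We also prepare short routes for Step 5. Let $s\ge2$. The facet $F_{m_s}$ contains the vertex $u=u_{m_s-1}$ of $C_{s-1}$ and a vertex $r$ of $C_s$. Both are private. Let $x\in C_{s-1,t}$ hide $u$, let $y\in C_{s,t}$ hide $r$, and let $x'\in C_{s,t}$ have the same colour as $x$.

If $x'\ne y$, replace the star $\rho^0_{s,t}*C_{s,t}$ by $\partial\rho^0_{s,t}*K$. Here $K$ is the disc formed by the cones from two new private vertices $z,z'$ over the two arcs of $C_{s,t}$ between $x'$ and $y$, together with the triangles $zz'x'$ and $zz'y$. Now some facet at $y$ shares a ridge with a facet at $x'$, and neither lies in a ball $B^\pm$.

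Call the resulting manifold $Y_2$. It is pl homeomorphic to $X$ and has $O(N)$ facets. Its non-private vertices, and the vertices of $Y_0$, have bounded degree. The Claim still holds.

For each $t$, and for $s=2,\dots,S$ in turn, apply Lemma 1.1 to $B^+_{s-1,t}$ and $B^-_{s,t}$. Identify the two cycles by colour. Identify $\rho^+_{s-1,t}$ with $\rho^-_{s,t}$ by a bijection to be chosen in Step 5.

We check the hypotheses at each stage. Edges between vertices of type $t$ are edges of the cycles. A vertex of $\rho^\pm_{s,t}$ is adjacent only to vertices of $C_{s,t}$ and to private vertices in the subdivided simplex $\rho_{s,t}$. Hence the two balls are still induced, and no edge joins them. For the same reason, corresponding private vertices have no common neighbour.

Now take corresponding vertices of the two cycles. They have no common neighbour of type $t$. By the Claim, they have none of another type, and no private one which is still unidentified. A private vertex that has already been identified is not adjacent to $C_{s,t}$. So Lemma 1.1 applies.

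We obtain a combinatorial manifold $Y_3$ with $O(N)$ facets. It has one vertex for each of the $16qLT$ labels, and $O(\sqrt N)$ private vertices. It arises from $|Y_2|$ by adding $T(S-1)$ handles.

*Step 5: cancelling the handles.* Fix $s\ge2$ and $t$, and consider in $Y_2$ the route through the stars of $x,u,r,y,x'$. The vertices $u$ and $r$ lie in no ball $B^\pm$. The link of each of $x,y,x'$ meets these balls in two $(d-1)$-balls with just two points in common. Since $d\ge4$, Alexander duality shows that their complement in the link is connected.

So any ridge of $\partial B^+_{s-1,t}$ at $x$ can be joined along this route to any ridge of $\partial B^-_{s,t}$ at $x'$ by an arc which otherwise misses all the balls. The arc can be chosen to avoid the $(d-2)$-skeleton and to cross boundedly many ridges.

Choose its ends to correspond under the identification, so that it closes up to a circle in $Y_3$. An odd permutation of $\rho^-_{s,t}$ reverses the orientation of $\partial B^-_{s,t}$. So we can choose the bijection in Step 4 to make this circle orientation-preserving. By general position, the $T(S-1)$ circles are disjoint.

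Each circle has a neighbourhood $S^1\times D^{d-1}$. It runs once over its own handle and misses the balls used for the others. Replacing this neighbourhood by $D^2\times S^{d-2}$ cancels the handle, for any framing. This surgery commutes with the later handle additions. So surgery on all the circles gives a manifold pl homeomorphic to $|Y_2|$.

Finally we count. Each circle meets boundedly many facets, and each facet meets boundedly many circles. So only finitely many combinatorial configurations occur. We can therefore subdivide the facets and ridges that are met, each with boundedly many new vertices, so that the circles have disjoint regular neighbourhoods which are subcomplexes of bounded size.

For each of the finitely many types of neighbourhood, fix a triangulated $D^2\times S^{d-2}$ having the required boundary as an induced subcomplex. The surgeries then add only $O(\sqrt N)$ vertices and facets. $\Box$

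## 5 The square root law

For surfaces, the minimal triangulations were determined by Ringel and by Jungerman and Ringel; see [12]. For hyperbolic surfaces they have order $\sqrt{\mathrm{area}}$ vertices. We now obtain the analogue in dimensions $d\ge4$.

We use the following theorem on bounded geometry (Bowditch [6]; compare [4]). A closed Riemannian $d$-manifold with sectional curvatures in $[-\kappa^2,\kappa^2]$ and injectivity radius at least $\varepsilon$ has a smooth triangulation which is bilipschitz for the metric with regular unit simplices. The bilipschitz constant depends only on $d,\kappa,\varepsilon$. By volume comparison, this combinatorial triangulation has bounded degrees, and its number of vertices is at most a constant times the volume.

**Theorem 4.** *Let $d\ge4$. Let $M$ be a closed connected Riemannian $d$-manifold of volume $V$, with sectional curvatures in $[-\kappa^2,-1]$.*

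*$(a)$ Every triangulation of $M$ satisfies*
$$f_0\ge c\sqrt V,\qquad g_2\ge cV,\qquad f_j\ge cV\quad(1\le j\le d),$$
*where $c=c(d,\kappa)>0$.*

*$(b)$ If the injectivity radius of $M$ is at least $\varepsilon$, then $M$ has a combinatorial triangulation with*
$$f_0\le C\sqrt V,\qquad g_2\le CV,\qquad f_j\le CV\quad(1\le j\le d),$$
*where $C=C(d,\kappa,\varepsilon)$.*

**Proof.** Theorem 2 gives the lower bound for $g_2$. We have $g_2\le f_1\le f_0^2/2$. Every edge lies in a $j$-face, so $f_1\le\binom{j+1}{2}f_j$. This proves $(a)$. For $(b)$, apply Theorem 3 to the triangulation of bounded geometry. $\Box$

**Corollary 5.** *Let $M$ be a closed connected negatively curved manifold of dimension $d\ge4$. The least number of vertices in a triangulation of a connected $k$-sheeted cover of $M$ lies between $c\sqrt k$ and $C\sqrt k$, where $c,C>0$ depend only on $M$.*

**Proof.** Rescale so that the curvature is at most $-1$. Covers have the same curvature bounds, and the injectivity radius does not decrease. $\Box$

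**Corollary 6.** *For $d\ge4$ there is $c=c(d)>0$ such that every $n$-vertex triangulation of a closed connected hyperbolic $d$-manifold $M$ satisfies*
$$\binom{n-d-1}{2}\ \ge\ g_2\ \ge\ c\sum_j\beta_j(M;\mathbb Q).$$
*If $d$ is even and the injectivity radius is at least $\varepsilon$, then the least $n$ is of order $\sqrt{|\chi(M)|}$, with constants depending only on $d$ and $\varepsilon$.*

**Proof.** By Gromov's theorem [2], the sum of the Betti numbers is at most a dimensional constant times the volume. For even $d$, the volume is proportional to $|\chi(M)|$. Now apply Theorem 4. $\Box$

The *covering type* of a space, due to Karoubi and Weibel [14], is the least size of a good open cover of a homotopy equivalent space.

**Corollary 7.** *Under the hypotheses of Theorem 4$(b)$, the covering type of $M$ is of order $\sqrt V$.*

**Proof.** The nerve of such a cover is homotopy equivalent to $M$, so Lemma 2.2 gives the lower bound. The open vertex stars of the triangulation in Theorem 4$(b)$ give the upper bound. $\Box$

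**Remark 5.1.** Our constants are far from optimal, so we obtain orders of magnitude and not exact minima. The injectivity radius enters only through the triangulation to which Theorem 3 is applied. We do not address what happens to Theorem 4$(b)$ without this hypothesis.

We close by comparing Theorem 4 with the nearest earlier results. The Gromov–Thurston estimate [10] gives $f_d\ge cV$. The Dehn–Sommerville relations give $f_d=O(n^{\lfloor d/2\rfloor+1})$ for an $n$-vertex triangulation. Together these give $n\ge cV^{1/(\lfloor d/2\rfloor+1)}$, which has the square root exponent only in dimensions two and three.

Lazarovich [15] proved that the number of cells in the 2-skeleton of a simplicial classifying space grows linearly with the index of a subgroup of a one-ended hyperbolic group. This counts triangles as well as edges, and so yields a cube root for the vertices. The bounds of [20] and [17] on $g_2$ give a square root when the first Betti number, or the rank of the fundamental group, is comparable with the volume. Theorem 4 needs no such hypothesis.
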